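\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\Rev}{\mathrm{Rev}}

\title{Revenue Maximization with Ex-Post Budget Constraints:\\ Beyond $e/(e-1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a seller with $m$ items and $n$ independent additive bidders, each of whom has a private budget that may be correlated with her values. The seller must respect budgets and individual rationality ex post. Daskalakis, Devanur and Weinberg gave a polynomial-time $\epsilon$-BIC mechanism that is a $3$-approximation to the optimal revenue, up to an additive $\epsilon$. We improve the factor to $25/16=1.5625$, with no additional assumptions. Our mechanism is exactly Bayesian incentive compatible and has no additive loss.

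The main ingredient is a $0.6403$-approximation for the mixed-sign virtual welfare problem that arises in this setting. That problem contains the maximum generalized assignment problem, and independent rounding of its configuration LP gives $1-1/e\approx0.6321$. We do better by letting bidders request halves of items, and by showing that contention reduces the cost of exceeding a budget faster than it reduces value.
\end{abstract}

\section{Introduction}

A bidder with a hard budget cannot hand over more than a fixed sum, however much she values what she wins. Mechanisms with the best known revenue guarantees often meet this constraint by collecting money from losers too. If a bidder may never pay more than her budget, nor more than the value of the items she actually receives, then payments are tied to realized bundles. The seller now faces a packing problem on top of the incentive constraints.

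Daskalakis, Devanur and Weinberg~\cite{DDW} gave the first constant-factor approximation for this problem. Their mechanism is $\epsilon$-Bayesian incentive compatible ($\epsilon$-BIC) and earns $\OPT/3-\epsilon$. We know of no later improvement. \emph{Our main result is a polynomial-time mechanism that earns at least $0.64\cdot\OPT$ and is
\begin{itemize}
\item exactly BIC,
\item ex-post individually rational (IR), and
\item ex-post budget respecting,
\end{itemize}
for any number of items and additive bidders, with private budgets that may be correlated with values.} The model and the benchmark are those of~\cite{DDW}. The formal statement is Theorem~\ref{thm:main}.

\subsection{Overview of Techniques}

As in~\cite{DDW}, the task reduces to maximizing a virtual welfare in which each bidder has a budgeted-additive term and an additive term of arbitrary sign. We view this as additive profit minus a penalty for exceeding the budget. We solve the configuration LP and round it in two ways.

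In the first rounding, every bidder draws a bundle from the LP solution and conflicts are resolved item by item. A request succeeds with probability $1-1/e$, plus a bonus that grows with the LP probability of the request. This rounding is at its worst when those probabilities are small.

The second rounding is designed for small probabilities. A bidder reserves slots, and each slot asks for one half of each of two items. Halving reduces the variance of the demand for an item. If all requests were rare and could be halved at no cost, the fraction of the item used would rise from $1-1/e$ to $1-2/e^2$. The difficulty is to separate the two halves of a request while keeping the slots within the budget. We do so by two shifts, one along the items sorted by value and one along blocks of slots sorted by total length.

The penalty needs its own argument. The second rounding may pay it in full while collecting only about two thirds of the profit. We show that the first rounding has room to make up for this: a minimal bundle that exceeds its budget survives intact with probability at most $0.541$.

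To turn the algorithm into a mechanism, we simulate it against the prior, record the gap between the intended and the sampled interim rules, and repay that gap with small probability. The repayment is unbiased, so the incentive constraints hold exactly.

\subsection{Related Work}

The closest work is~\cite{DDW}, to which we refer for the earlier literature on budgets. It isolates the virtual welfare problem and applies the reduction of Cai, Daskalakis and Weinberg~\cite{CDW}. Bhalgat, Gollapudi and Munagala~\cite{BGM} obtain such reductions by multiplicative weights, and treat ex-post budgets for divisible items. Cai et al.~\cite{COVZ} obtain exact BIC with a small additive loss for bidders without budgets. Bhawalkar et al.~\cite{BMMP} obtain BIC, interim IR mechanisms by contention resolution. The analysis of our reduction uses the drift-plus-penalty method from queueing control~\cite{Neely}.

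For the maximum generalized assignment problem (GAP), Fleischer et al.~\cite{FGMS} obtain $1-1/e-\epsilon$ from the configuration LP. Their method adapts to our setting, so $e/(e-1)$ is the natural baseline. Feige and Vondr\'ak~\cite{FV} improve on $1-1/e$ by a very small constant, and theirs is the best published bound for GAP that we know of (see also~\cite{Vis}). The plan of treating large and small request probabilities by different roundings is due to them. Wu and Liu~\cite{WL} obtain $0.64443$ for monotone submodular welfare with demand queries. That result does not apply here, because our virtual valuations are neither monotone nor nonnegative.

We borrow three further devices. Matching items to slots comes from Shmoys and Tardos~\cite{ST}. Shifting along a sorted list comes from bin packing~\cite{FL}. The attenuated clocks in our first rounding are those of Lee and Singla~\cite{LS}.

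When the prior is a point mass, the problem is maximum budgeted allocation. This has a $4/3$-approximation~\cite{CG,Sri}, improved slightly in~\cite{Kal}. It is NP-hard to approximate within a factor below $16/15$~\cite{CG}, and below $243/227$ under the Unique Games Conjecture~\cite{Vis}.

\subsection{Conclusions and Future Work}

We do not determine the optimal approximation factor. The natural target is $4/3$, which would essentially match what is known without incentives, and we fall short of it. Reaching it through virtual welfare maximization would also give a $4/3$-approximation for GAP (Section~\ref{sec:gap}). It would be interesting to know whether the structure of incentive constraints allows one to avoid this obstacle.

\section{Preliminaries}

\paragraph{Bidders.} A type $t=(\vec v,b)$ consists of nonnegative item values and a nonnegative budget. We write $v(S)=\sum_{j\in S}v_j$, and use the same notation for other vectors indexed by items. Bidder $i$ draws her type from a finite set $T_i$, independently of the others. The input lists all types with their positive probabilities, and all numbers are rational. Algorithms may flip coins of rational bias.

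\paragraph{Mechanisms.} Let $\pi_{ij}(t)$ be the probability that bidder $i$ gets item $j$ when she reports $t$, and let $p_i(t)$ be her expected payment. Both are taken over the other bidders' types and all of the mechanism's randomness.

\begin{definition}
A mechanism is \emph{admissible} if it always awards disjoint bundles $S_i$ and charges each bidder $i$ an amount in $[0,\min\{b_i,v_i(S_i)\}]$. Equivalently, it is ex-post IR, ex-post budget respecting, and makes no positive transfers.
\end{definition}

\begin{definition}
A mechanism is \emph{BIC} if for every $i$ and all $t=(\vec v,b)$ and $t'$ in $T_i$,
\[
\vec v\cdot\vec\pi_i(t)-p_i(t)\ \ge\ \vec v\cdot\vec\pi_i(t')-p_i(t').
\]
\end{definition}

Let $\OPT$ be the largest expected revenue of an admissible BIC mechanism. A second model in~\cite{DDW} imposes the inequality only when the budget of $t'$ is at most $b$. Our statements and proofs hold unchanged in that model.

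\subsection{Reduction from Mechanism to Algorithm Design}

The following problem was introduced in~\cite{DDW}.

\medskip
\noindent\textbf{Budgeted-Additive Virtual Welfare Maximization (BAVWM).}\\
\textsc{Input}: Budgets $b_i\ge0$, values $v_{ij}\in[0,b_i]$, multipliers $\lambda_i\ge0$, and numbers $w_{ij}$ of arbitrary sign.\\
\textsc{Output}: Disjoint bundles $S_1,\dots,S_n$.\\
\textsc{Goal}: Maximize $\sum_if_i(S_i)$, where $f_i(S)=\lambda_i\min\{b_i,v_i(S)\}+w_i(S)$.
\medskip

Denote the optimum by $\opt$. For $\alpha\le1$, an \emph{$\alpha$-approximation algorithm} has expected value at least $\alpha\cdot\opt$ on every instance. The next theorem, proved in Section~\ref{sec:structure}, takes the place of the reduction of~\cite{CDW}.

\begin{theorem}\label{thm:reduction}
Suppose BAVWM has a polynomial-time $\alpha$-approximation algorithm. Then for every $\epsilon>0$ there is an admissible BIC mechanism with expected revenue at least $(\alpha-\epsilon)\OPT$. It runs in time polynomial in the input length and $1/\epsilon$.
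\end{theorem}

\subsection{The Configuration LP}

We first simplify the instance.

\begin{observation}\label{obs:sign}
It suffices to approximate instances in which every $w_{ij}\le0$.
\end{observation}
\begin{proof}
Let $d_j=\max\{0,\max_iw_{ij}\}$, and subtract $d_j$ from every $w_{ij}$. The optimum drops by at most $\sum_jd_j$. Given an allocation for the new instance, give each unallocated item with $d_j>0$ to a bidder attaining $d_j$. The original value of the result is at least the new value of the given allocation plus $\sum_jd_j$.
\end{proof}

Assume this from now on. Define the \emph{profit} $c_{ij}=\lambda_iv_{ij}+w_{ij}$ and the \emph{overflow} $o_i(S)=\max\{0,v_i(S)-b_i\}$. Then
\[
f_i(S)=c_i(S)-\lambda_io_i(S).
\]
Call $S$ \emph{lean} for $i$ if $c_{ij}\ge0$ for all $j\in S$ and no proper subset of $S$ overflows. Deleting an item of negative profit does not decrease $f_i$. Neither does deleting $j$ when $S\setminus\{j\}$ overflows, because $w_{ij}\le0$. So any set can be trimmed to a lean one without loss.

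\begin{lemma}\label{lem:lp}
For any fixed $\epsilon>0$, we can compute in polynomial time an integer $N$ divisible by $40$ and lean sets $S_i^1,\dots,S_i^N$ for each bidder, such that the fractions $x_{ij}=|\{l:j\in S_i^l\}|/N$ satisfy
\[
\sum_ix_{ij}\le1\ \text{ for all }j,\qquad\text{and}\qquad\frac1N\sum_{i,l}f_i(S_i^l)\ge(1-\epsilon)\opt.
\]
\end{lemma}
\begin{proof}
The configuration LP maximizes $\sum_{i,S}\mu_{iS}f_i(S)$ over $\mu\ge0$, subject to $\sum_S\mu_{iS}\le1$ for each $i$ and $\sum_i\sum_{S\ni j}\mu_{iS}\le1$ for each $j$. Its value is at least $\opt$. Its dual minimizes $\sum_iu_i+\sum_jq_j$ over $u,q\ge0$ with $u_i\ge f_i(S)-q(S)$ for all $i,S$.

The function $f_i(S)-q(S)$ can be maximized within a factor $1-\epsilon$ as follows. Discard the items with $r_j:=c_{ij}-q_j\le0$. Singletons do not overflow, so the maximum is at least $r^*=\max_jr_j$. Round each $r_j$ down to a multiple of $\epsilon r^*/m$. For each rounded total, find by dynamic programming a set with the smallest $v_i(S)$. The best of these sets loses at most $\epsilon r^*$.

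As in~\cite{FGMS}, run the ellipsoid method with this oracle to look for a dual solution of cost at most $\Theta$. If a point $(u,q)$ is accepted, then $(u/(1-\epsilon),q)$ is feasible, so the LP value is at most $\Theta/(1-\epsilon)$. Otherwise the polynomially many sets generated support a primal solution of value at least $\Theta$. Binary search gives a $(1-2\epsilon)$-approximate solution $\mu$ with polynomial support size $s$.

Discard the sets of negative value and choose $N\ge s/\epsilon$ divisible by $40$. List $\lceil(N-s)\mu_{iS}\rceil$ copies of each $S$ for bidder $i$. Each bidder gets at most $N$ sets, and each item appears at most $N$ times in all. Trim the sets and pad the lists with empty sets. The value is at least $(1-3\epsilon)\opt$, and we rescale $\epsilon$.
\end{proof}

Fix such lists, and let $\Pi=\frac1N\sum_{i,l}\lambda_io_i(S_i^l)$ be their total penalty. Their value is $\sum_{i,j}c_{ij}x_{ij}-\Pi$, and $c_{ij}\ge0$ whenever $x_{ij}>0$.

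\subsection{The Generalized Assignment Problem}\label{sec:gap}

In GAP, items have bin-dependent integer sizes and profits, and we seek a packing of maximum profit. This is a special case of BAVWM. Take the $b_i$ to be the capacities and the $v_{ij}$ to be the sizes, giving size and profit $0$ to an item in a bin that it does not fit. Choose $\lambda_i$ larger than the sum of all profits, and choose $w_{ij}$ so that $c_{ij}$ is the given profit. An overfull bundle then has negative value and can be emptied. So any approximation for BAVWM gives the same approximation for GAP.

\section{Main Results}

Section~\ref{sec:computation} gives the algorithm for BAVWM and derives the main theorem. Section~\ref{sec:structure} describes the mechanism and proves Theorem~\ref{thm:reduction}.

\subsection{Computational Results}\label{sec:computation}

For $x\in[0,1]$, write $\hat x=\min\{x,0.15\}$ and define
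\[
P(x)=1-\frac1e+\frac{\hat x}{2e},\qquad
\psi(x)=1.246-2.2\hat x,\qquad
H(x)=1-Ae^{-\psi(x)},
\]
where $A=e^{-0.4}/0.6\approx1.1172$. The functions $P$ and $H$ are the rates at which our two roundings collect profit. The first increases with $\hat x$ and the second decreases.

\paragraph{Rounding whole bundles.}

\begin{theorem}\label{thm:whole}
The lists can be rounded to a random allocation of expected value at least
\[
\sum_{i,j}c_{ij}x_{ij}P(x_{ij})-0.541\,\Pi.
\]
\end{theorem}
\begin{proof}
Each bidder independently draws one of her $N$ sets uniformly and requests its items. Each item $j$ is then assigned in two stages, using fresh randomness. Write $x_i=x_{ij}$, ignore bidders with $x_i=0$, and let $x_0=1-\sum_ix_i$.

\emph{Stage one.} A bidder $i$ who requests $j$ gets a clock that rings at time $s\in[0,1]$ with density $e^{-x_is}$, and with the remaining probability never rings. A dummy bidder has an exponential clock of rate $x_0$. The first clock to ring in $[0,1]$ wins the item, which is discarded if the dummy wins.

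Unconditionally, bidder $k$ has not rung by time $s$ with probability $e^{-x_ks}$. So, given any set of bidder $i$ that contains $j$, she wins $j$ in this stage with probability $\int_0^1e^{-s}ds=1-1/e$.

\emph{Stage two.} This stage runs if no clock rings in $[0,1]$, which has probability $1/e$. Conditioned on that event, the bidders request $j$ independently, with probabilities
\[
\omega_i=1-(1-x_i)e^{x_i}=\sum_{k\ge2}\frac{(k-1)x_i^k}{k!}\ \ge\ \beta_i\Big(1+\frac{2\hat x_i}3\Big),
\qquad\text{where }\beta_i=\frac{x_i\hat x_i}2.
\]
Number the bidders so that $x_i$ is nondecreasing, and scan them in this order. If $j$ is still free and $i$ requests it, give it to her with probability
\[
\frac{\beta_i}{\omega_i\,(1-\sum_{k<i}\beta_k)}.
\]
This is at most $1$, since $\sum_{k<i}\beta_k\le\hat x_i/2$ and $(1+2\hat x_i/3)(1-\hat x_i/2)\ge1$. By induction, $i$ wins with conditional probability exactly $\beta_i$. So, given any set of hers that contains $j$, she wins $j$ in stage two with probability $\hat x_i/(2e)$. The expected profit is therefore $\sum_{i,j}c_{ij}x_{ij}P(x_{ij})$.

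\emph{The penalty.} Condition on bidder $i$ drawing a set $S$ that overflows. Since $S$ is lean, she pays a penalty only if she wins all of $S$. Since $v_{ij}\le b_i$ for every item, $S$ contains two distinct items $j,j'$.

Let $\phi_j$ be the probability that she wins $j$ in stage one, given the sets drawn by all bidders. With $a_k(s)=1-e^{-x_ks}$,
\[
\phi_j=\int_0^1e^{-(x_i+x_0)s}\prod_{k\ne i\text{ requesting }j}\Big(1-\frac{a_k(s)}{x_k}\Big)\,ds.
\]
Write $\phi_j^2$ as a double integral over $s,s'$ and take expectations. A bidder $k\ne i$ with $x_k=x$ contributes the factor
\[
1-a_k(s)-a_k(s')+\frac{a_k(s)a_k(s')}x
=e^{-x(s+s')}\Big[1+\frac{1-x}x(e^{xs}-1)(e^{xs'}-1)\Big].
\]
We have $e^{xs}-1\le s(e^x-1)\le sx/(1-x/2)$ and $1-x\le(1-x/2)^2$. So the bracket is at most $1+xss'\le e^{xss'}$, and
\[
\E\phi_j^2\le\int_0^1\!\!\int_0^1e^{-s-s'+ss'}\,ds\,ds'=\frac1e\sum_{k\ge0}\frac1{k!\,(k+1)^2}<0.485.
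\]
Given the draws, different items are assigned independently. By Cauchy--Schwarz, she wins both $j$ and $j'$ in stage one with probability $\E[\phi_j\phi_{j'}]<0.485$. She wins at least one of them in stage two with probability at most $0.15/e<0.056$. Hence the expected penalty is at most $0.541\,\Pi$.
\end{proof}

\paragraph{Rounding with halves.}
Fix a bidder and drop her index. A \emph{slot} has a size, which is the sum of a nonnegative \emph{length} and a nonnegative \emph{excess}. It holds at most two \emph{tokens}. Each token is labelled by an item $j$ such that $v_j$ is at most the size of the slot. An \emph{offer} is a collection of slots of total length at most $b$. If each slot of an offer receives at most one of the items named on its tokens, the overflow is at most the total excess.

An offer's \emph{demand} for $j$ is $y_j=0$, $\frac12$ or $1$, according as it has zero, one, or at least two tokens of $j$. Define
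\[
\sigma(x)=\begin{cases}\min\{x,0.075\}&\text{if }x\le0.15,\\0&\text{if }x>0.15.\end{cases}
\]
This is the part of a request probability $x$ that we try to split into halves.

\begin{lemma}\label{lem:offers}
We can compute in polynomial time a distribution over offers whose expected total excess is at most $1.068\cdot\frac1N\sum_lo(S^l)$, and which has the following properties for every item $j$. Let $x=x_j$, $\sigma=\sigma(x)$, $u=\Pr[y_j>0]$ and $h=\Pr[y_j=\frac12]$. Then
\begin{enumerate}
\item[(a)] $u-0.3h\ge0.89\,\big(x+0.4\sigma-2\sigma^2-3.5\sigma(x-\sigma)\big)$;
\item[(b)] $u\le0.89(x+\sigma)$ and $h\le1.78\sigma$;
\item[(c)] $\E y_j\ge0.8x$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each occurrence $j\in S^l$, give $S^l$ a slot of size $v_j$ holding one token of $j$. Its length is $v_j$ if $S^l$ does not overflow, and $v_jb/v(S^l)$ otherwise. The slots of $S^l$ thus have total length at most $b$ and total excess $o(S^l)$.

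\emph{Step 1: placing second tokens.} The \emph{owners} are the $N$ sets together with $3N/40$ spare owners. At all times exactly $3N/40$ owners have an \emph{open seat}, one each. Initially these are the spare owners. The open seat of a set is the second place in one of its slots.

Process the items in nonincreasing order of $v_j$. For item $j$, we choose $\sigma N$ of its $xN$ occurrences to be \emph{split}. Every other occurrence is \emph{whole}, and its slot receives a second token of $j$. If $\sigma>0$, the split occurrences are handled as follows.
\begin{enumerate}
\item Split every occurrence whose set has an open seat, and put its second token in that seat. There are at most $\min\{xN,3N/40\}=\sigma N$ of these. We say that the slot of this occurrence is \emph{linked} to the earlier slot that contains the seat.
\item Choose the remaining split occurrences arbitrarily, and put their second tokens in distinct unused open seats. There are enough seats, and none of their owners contains $j$.
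\item Declare the second place in the slot of each split occurrence to be the open seat of its set.
\end{enumerate}
This closes $\sigma N$ seats and opens $\sigma N$, and no owner ends with two. Tokens fit their slots because of the processing order. Call the $2\sigma N$ tokens of the split occurrences \emph{singles}.

\emph{Step 2: cores and blocks.} The links divide the slots of each set into chains, each listed in processing order. The \emph{block} of a set consists of the second, fourth, sixth, \dots\ slots of each of its chains. The other slots form its \emph{core}. Every block slot is no larger than its predecessor in the chain. So the block has length at most $b/2$, and it carries at most half of the set's excess.

Consider the tokens of one item $j$. The slot of a whole occurrence is a chain by itself, so it lies in the core. An occurrence split by rule~1 has one single in the core and one in the block. An occurrence split by rule~2 has one single in the first slot of a chain, hence in the core. Its other single is the only token of $j$ held by some other owner. Consequently:
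\begin{itemize}
\item a block holds at most one token of $j$, and all blocks together hold at most $\sigma N$;
\item a core holds no token of $j$, or one single, or one whole occurrence.
\end{itemize}

\emph{Step 3: the distribution.} Renumber the sets so that block lengths are nonincreasing, and let $\gamma=0.89$. We use the following offers.
\begin{itemize}
\item For each $\Delta\in\{0,\dots,N/5-1\}$ and each $l\le N$, take core $l$ together with block $l+\Delta$, or alone if $l+\Delta>N$. This offer has probability $5\gamma/N^2$.
\item For each such $\Delta$ and each $l\le\Delta$, take two copies of block $l$, tokens included. This offer has probability $0.7\cdot5\gamma/N^2$.
\item For each spare owner that received a token, say of $j$, take one slot of length $v_j$ and excess $0$ with two tokens of $j$. This offer has probability $0.7\gamma/N$.
\end{itemize}
All of these have length at most $b$; for the first kind, this is because block $l+\Delta$ is no longer than block $l$. Their total probability is at most $\gamma(1+0.07+0.0525)<1$. The empty offer gets the rest.

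Each core is used with total probability $\gamma/N$. For each $\Delta$, each block is either attached to exactly one core or doubled. Doubling counts its excess with weight $2\cdot0.7=1.4$ instead of $1$. A block carries at most half the excess of its set, so $S^l$ contributes at most $1.2\gamma\,o(S^l)/N=1.068\,o(S^l)/N$ to the expected excess.

To prove (a), score an offer by $0$, $0.7$ or $1$ when $y_j$ is $0$, $\frac12$ or $1$. The expected score is $u-0.3h$. Ignore for the moment the offers in which both a core and a block hold tokens of $j$. Then each whole occurrence contributes $\gamma/N$. Each single contributes $0.7\gamma/N$, whether it appears as a half or is doubled in an offer whose probability is scaled by $0.7$. These contributions sum to $\gamma(x+0.4\sigma)$.

This count is too large by $0.4$ when a block's single meets a core's single, and by $0.7$ when it meets a whole occurrence. A given core and a given block are combined with probability at most $5\gamma/N^2$. Suppose the blocks hold $\beta N$ singles, so that $\beta\le\sigma$. The two kinds of meeting then have probabilities at most
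\[
5\gamma\beta(2\sigma-\beta)\le5\gamma\sigma^2
\qquad\text{and}\qquad
5\gamma\sigma(x-\sigma),
\]
respectively. This proves (a).

Part (b) holds because each of the $2\sigma N$ singles and $(x-\sigma)N$ whole occurrences is used with probability at most $\gamma/N$, and $y_j=\frac12$ requires a single.

For (c), repeat the count with score $y_j$. Each single now contributes at least $\gamma/(2N)$, and only the second kind of meeting causes a loss, of $\frac12$. Thus $\E y_j\ge\gamma(x-2.5\sigma(x-\sigma))$. Either $\sigma=0$, or $x\le0.15$ and $\sigma(x-\sigma)\le x^2/4\le0.0375x$. In both cases $\E y_j\ge0.8x$.
\end{proof}

Now let the bidders draw offers independently from these distributions, and let $y_{ij}$ be the demand of bidder $i$ for item $j$.

\begin{lemma}\label{lem:item}
For every item $j$ and every set $I$ of bidders,
\[
\E\min\Big\{1,\sum_{i\in I}y_{ij}\Big\}\ \ge\ \sum_{i\in I}x_{ij}H(x_{ij}).
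\]
\end{lemma}
\begin{proof}
Drop the index $j$. Let $Y=\sum_{i\in I}y_i$ and $s=\sum_{i\in I}x_i\le1$.

Suppose first that $s\le0.4$. We have $\min\{1,Y\}\ge1-\prod_{i\in I}(1-y_i)$. Independence, part (c) and concavity give
\[
\E\min\{1,Y\}\ge1-e^{-0.8s}\ge\frac{1-e^{-0.32}}{0.4}\,s\ge0.68s.
\]
This suffices, since $H(x)\le H(0)<0.68$.

Now suppose that $s>0.4$. Let $u_i,h_i$ be as in Lemma~\ref{lem:offers}, and put $z=\frac12\sum_{i\in I}h_i/(1-u_i)$. Because $Y$ is half-integral,
\[
1-\E\min\{1,Y\}=\Pr[Y=0]+\tfrac12\Pr[Y=\tfrac12]=(1+z)\prod_{i\in I}(1-u_i).
\]
The inequality $r\le e^{r-1}$ at $r=0.6(1+z)$ says that $1+z\le Ae^{0.6z}$. Therefore
\begin{equation}\label{eq:cert}
\E\min\{1,Y\}\ge1-A\exp\Big(-\sum_{i\in I}\Psi_i\Big),
\qquad\text{where }\Psi_i=-\ln(1-u_i)-\frac{0.3h_i}{1-u_i}.
\end{equation}

We claim that $\Psi_i\ge x_i\psi(x_i)$. Drop the index $i$ as well, and set $V=u-0.3h$ and $\delta=0.3h/(1-u)$. Then $1-V=(1-u)(1+\delta)$, so
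\[
\Psi=-\ln(1-V)+\ln(1+\delta)-\delta\ \ge\ V+\frac{V^2}2-\frac{\delta^2}2.
\]
If $\sigma=0$, then $\delta=0$. Otherwise (b) gives $u\le0.89\cdot0.225$ and $\delta\le0.668\sigma$. So $\delta^2/2\le0.224\sigma^2$ in either case. We apply (a) in three ranges.
\begin{itemize}
\item If $x\le0.075$, then $V\ge1.246x-1.78x^2$. Hence $\Psi\ge1.246x-2.004x^2\ge x\psi(x)$.
\item If $0.075<x\le0.15$, then $V\ge0.656x+0.0342$ and $\delta^2/2\le0.00126$. Hence
\[
\Psi-x\psi(x)\ge2.415x^2-0.5676x+0.0335.
\]
This is positive, because $0.5676^2<0.3222<4\cdot2.415\cdot0.0335$.
\item If $x>0.15$, then $V\ge0.89x$ and $\delta=0$. Hence $\Psi\ge0.89x+0.396x^2\ge0.916x=x\psi(x)$.
\end{itemize}
This proves the claim.

Let $\bar\psi=\frac1s\sum_{i\in I}x_i\psi(x_i)$, which is at least $0.916$. By \eqref{eq:cert} and the claim, $\E\min\{1,Y\}\ge1-Ae^{-s\bar\psi}$. By Jensen's inequality, $\sum_{i\in I}x_iH(x_i)\le s(1-Ae^{-\bar\psi})$. It remains to show that
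\[
G(r)=1-Ae^{-r\bar\psi}-r(1-Ae^{-\bar\psi})
\]
is nonnegative for $r\in[0.4,1]$. The function $G$ is concave and $G(1)=0$. The value $G(0.4)$ increases with $\bar\psi$, and at $\bar\psi=0.916$ it exceeds $0.6-0.7745+0.1788>0$.
\end{proof}

\begin{theorem}\label{thm:halves}
The lists can be rounded in polynomial time to a random allocation of expected value at least
\[
\sum_{i,j}c_{ij}x_{ij}H(x_{ij})-1.068\,\Pi.
\]
\end{theorem}
\begin{proof}
Draw the offers. Form the bipartite graph that joins each slot of bidder $i$'s offer to the items $j$ on its tokens, with weight $c_{ij}$. Allocate the items by a maximum-weight matching. By Lemma~\ref{lem:offers}, the expected penalty is at most $1.068\,\Pi$.

To bound the profit, we exhibit a fractional matching. For each item $j$, serve the bidders in nonincreasing order of $c_{ij}$, giving bidder $i$ up to $y_{ij}$ until one unit is used. Spread her share over her tokens of $j$, with at most $\frac12$ per token. A slot has at most two tokens, so it receives at most one unit. The weight of this fractional matching is
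\[
\sum_j\int_0^\infty\min\Big\{1,\sum_{i:\,c_{ij}>\theta}y_{ij}\Big\}\,d\theta.
\]
By Lemma~\ref{lem:item}, its expectation is at least $\sum_{i,j}c_{ij}x_{ij}H(x_{ij})$. The bipartite matching polytope is integral, so the maximum-weight matching does at least as well.
\end{proof}

\paragraph{Combining the roundings.}

\begin{theorem}\label{thm:algorithm}
BAVWM has a randomized polynomial-time $0.6403$-approximation algorithm.
\end{theorem}
\begin{proof}
Apply Observation~\ref{obs:sign}, and then Lemma~\ref{lem:lp} with $\epsilon=10^{-5}$. Use Theorem~\ref{thm:whole} with probability $0.82$ and Theorem~\ref{thm:halves} with probability $0.18$.

The coefficient of $c_{ij}x_{ij}$ in the resulting bound is $0.82P(x_{ij})+0.18H(x_{ij})$. This is a concave function of $\hat x_{ij}\in[0,0.15]$, so it suffices to check the endpoints:
\begin{align*}
0.82P(0)+0.18H(0)&\ge0.82\cdot0.6321+0.18\cdot0.6786>0.6404,\\
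0.82P(0.15)+0.18H(0.15)&\ge0.82\cdot0.6597+0.18\cdot0.5529>0.6404.
\end{align*}
The coefficient of $-\Pi$ is $0.82\cdot0.541+0.18\cdot1.068<0.6404$. So the expected value is at least
\[
0.6404\Big(\sum_{i,j}c_{ij}x_{ij}-\Pi\Big)\ge0.6404\,(1-10^{-5})\,\opt.
\]

The first rounding uses irrational probabilities, but its outcome can be sampled in polynomial time within total variation distance $10^{-5}$. Replace any allocation of negative value by the empty one. All outcomes then have value in $[0,\opt]$, so the sampling error costs at most $10^{-5}\opt$.
\end{proof}

Our main result follows from Theorems~\ref{thm:reduction} and~\ref{thm:algorithm}, with $\epsilon=0.0003$.

\begin{theorem}\label{thm:main}
For additive bidders with private budgets, there is a randomized mechanism that runs in time polynomial in the input length and is exactly BIC, ex-post IR and ex-post budget respecting. It makes no positive transfers, and its expected revenue is at least $\frac{16}{25}\OPT$.
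\end{theorem}

\subsection{Structural Results}\label{sec:structure}

We now prove Theorem~\ref{thm:reduction}. As in~\cite{DDW}, the mechanism is essentially a distribution over approximate virtual welfare maximizers. The difference is a small additional component that corrects the sampling error.

For a type $t=(\vec v,b)$, let $\kappa(t)=\min\{b,v([m])\}$. The \emph{form} of an admissible mechanism is the vector $z\in[0,1]^d$, with $d=(m+1)\sum_i|T_i|$, that has \emph{item coordinates} $z_{itj}=\pi_{ij}(t)$ and \emph{payment coordinates} $z_{it0}=p_i(t)/\kappa(t)$. When $\kappa(t)=0$, the payment coordinate is fixed at $0$ in all vectors below.

Let $K$ be the polytope of all $z\in[0,1]^d$ that satisfy the BIC inequalities, whether or not $z$ is the form of a mechanism. Let $\Rev(z)$ be the expected revenue, which is linear in $z$. Let $\mathbf e$ have $1$ in the item coordinates and $0$ in the payment coordinates. The BIC inequalities are homogeneous, and adding a multiple of $\mathbf e$ changes neither them nor the revenue.

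\begin{lemma}\label{lem:correct}
If $W\in[-1,1]^d$ has nonnegative payment coordinates, then some efficiently implementable admissible mechanism has form $(W+2\mathbf e)/(3n)$.
\end{lemma}
\begin{proof}
Choose a bidder $i$ and a number $U\in[0,1]$ uniformly at random. If she reports $t$, give her every item $j$ with $U\le(2+W_{itj})/3$. When $U\le1/3$ she receives all the items, and in that event we charge her $\kappa(t)W_{it0}$.
\end{proof}

Let $\Lambda=\max_{z\in K}\Rev(z)$. Applying the lemma to a maximizer shows that $\Lambda/(3n)\le\OPT\le\Lambda$. If $\Lambda=0$ there is nothing to prove, so put $r(z)=\Rev(z)/\Lambda$. Assume that $1/\epsilon$ is an integer, and set
\[
L=9dn/\epsilon,\qquad B=12nL/\epsilon+2,\qquad R=6nB/\epsilon.
\]
Note that $(B-1)^2\ge B(B-2)=2LR$.

\medskip
\noindent\textbf{Phase One: simulation.} This phase does not look at the reports. Start with $W^0=0$. For $k=1,\dots,R$, let $W=W^{k-1}$. Stop if $\|W\|_\infty>B-1$, and otherwise do the following.
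\begin{enumerate}
\item Find a vertex $z^k$ of $K$ that maximizes $L\,r(z)-W\cdot z$.
\item Define a mechanism $M_k$. On a profile $(t_1,\dots,t_n)$, it runs the given algorithm with the reported budgets, with values $\min\{v_{ij},b_i\}$, and with
\[
w_{ij}=\frac{W_{it_ij}}{\Pr[t_i]},\qquad
\lambda_i=\begin{cases}W_{it_i0}/(\kappa(t_i)\Pr[t_i])&\text{if }W_{it_i0}\ge1,\\0&\text{otherwise.}\end{cases}
\]
It charges $\min\{b_i,v_i(S_i)\}$ if $\lambda_i>0$, and nothing otherwise.
\item For each $i$ and each $t\in T_i$, draw the other types from the prior and run $M_k$ once. Record bidder $i$'s allocation and normalized payment. This gives an unbiased estimate $a^k\in[0,1]^d$ of the form $\bar a^k$ of $M_k$.
\item Set $W^k=W+z^k-a^k$.
\end{enumerate}
Let $\tau$ be the number of rounds completed.

\medskip
\noindent\textbf{Phase Two: the sale.} Let $Z=R+3nB$. Choose each $k\le R$ with probability $1/Z$. If $k\le\tau$, run $M_k$ on the reports, and if $k>\tau$, sell nothing. With the remaining probability $3nB/Z$, run the mechanism of Lemma~\ref{lem:correct} for $W^\tau/B$.

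\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
\emph{Admissibility.} A coordinate of $W^k$ changes by at most $1$ per round, so $\|W^\tau\|_\infty\le B$. A payment coordinate can decrease only when it is at least $1$, so it stays nonnegative. Thus Lemma~\ref{lem:correct} applies, and every branch of Phase Two is admissible. There are polynomially many rounds. Each $W^k$ is a signed sum of vertices of a fixed polytope and of normalized outcomes, so it has polynomial bit length.

\emph{Incentives.} The event $k\le\tau$ is determined before round $k$. Hence $\E W^\tau=\E\sum_{k\le\tau}(z^k-\bar a^k)$. The form of the whole mechanism, averaged over the randomness of both phases, is therefore
\begin{equation}\label{eq:form}
\frac1Z\,\E\Big[\sum_{k\le\tau}\bar a^k+W^\tau+2B\mathbf e\Big]
=\frac1Z\Big(\E\sum_{k\le\tau}z^k+2B\mathbf e\Big).
\end{equation}
Every $z^k$ lies in $K$, so this vector satisfies the BIC inequalities exactly.

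\emph{Revenue.} Let $z^*$ be the form of an optimal mechanism, and let $r^*=\alpha\,r(z^*)\le1$. Consider a round $k$ that is carried out, with $W=W^{k-1}$. Obtain $W'$ from $W$ by zeroing the payment coordinates that are below $1$.

For any admissible mechanism with form $z$, the number $W'\cdot z$ is the expectation of $\sum_i\big(\lambda_i\cdot\text{payment}_i+w_i(S_i)\big)$. This is at most the expected optimum of the BAVWM instance in step~2, since truncating values at $b_i$ does not change $\min\{b_i,v_i(S_i)\}$. The mechanism $M_k$ obtains at least $\alpha$ times that expected optimum, and $\bar a^k$ vanishes on the zeroed coordinates. Hence
\[
W\cdot\bar a^k=W'\cdot\bar a^k\ge\alpha W'\cdot z^*\ge\alpha W\cdot z^*-d.
\]
Since $\alpha z^*\in K$, step~1 gives $W\cdot z^k\le\alpha W\cdot z^*+L(r(z^k)-r^*)$. Also $\|z^k-a^k\|_2^2\le d$. So, conditioned on the earlier rounds,
\[
\E\|W^k\|_2^2-\|W\|_2^2\le2W\cdot(z^k-\bar a^k)+d\le2L\,(r(z^k)-r^*)+3d.
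\]
Summing over the rounds that are carried out,
\[
\E\|W^\tau\|_2^2\le2L\Big(\E\sum_{k\le\tau}r(z^k)-r^*\,\E\tau\Big)+3dR.
\]
If $\tau<R$, then $\|W^\tau\|_2^2>(B-1)^2\ge2LR$. So in all cases $\|W^\tau\|_2^2\ge2Lr^*(R-\tau)$. Combining the two bounds,
\[
\E\sum_{k\le\tau}r(z^k)\ge R\Big(r^*-\frac{3d}{2L}\Big)=R\Big(r^*-\frac{\epsilon}{6n}\Big).
\]
Finally, $\Lambda\le3n\,\OPT$ and $R/Z=1/(1+\epsilon/2)$. By \eqref{eq:form}, the expected revenue is at least
\[
\frac{\alpha-\epsilon/2}{1+\epsilon/2}\,\OPT\ \ge\ (\alpha-\epsilon)\OPT.\qedhere
\]
\end{proof}

\end{document}
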